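\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{The exact codimension of stability of invariant surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We sharpen Forni's theorem on the stability of invariant surfaces of flat geodesic flows. For every translation surface, almost every direction, and every $r>1$ outside a discrete set, the nearby Hamiltonians for which the invariant surface persists with $C^r$-conjugate dynamics form a $C^1$ submanifold. We compute its codimension from the Kontsevich--Zorich exponents, and we construct the invariant surfaces with the optimal loss of $3+\eps$ derivatives. We also show that arbitrarily small perturbations can destroy all invariant surfaces homologous to the zero section.
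\end{abstract}

\maketitle

\section{Introduction}

The geodesic flow of a translation surface preserves the momentum, so that each value $\xi\in\R^2$ determines an invariant copy $M_\xi$ of the surface. In genus one these are tori, and KAM theory describes their fate precisely. In almost every direction the torus survives all small $C^\ell$ perturbations with $\ell>4$. For $1<r<\ell-3$ it becomes a $C^{r+1}$ graph on which the flow is $C^r$-conjugate to the linear one \cite{Sa04}. This paper proves a statement of the same precision in higher genus.

\smallskip
The new feature in higher genus appears already in the linearized problem. Forni \cite{F97} discovered that the cohomological equation of a typical translation flow has distributional obstructions, whose number grows with the regularity required of the solution. Marmi, Moussa and Yoccoz \cite{MMY05} gave a dynamical treatment, which was refined in \cite{MY16}. For almost all surfaces, the orders of the obstructions were expressed through Lyapunov exponents by Forni \cite{F21} in the Sobolev scale and by Fr\k{a}czek and Kim \cite{FK} in the H\"older scale.

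\smallskip
For perturbations of the translation flow itself, the local $C^r$ conjugacy class is a submanifold of known codimension. This is due to Marmi, Moussa and Yoccoz \cite{MMY12}, and it was extended to some cases with zero exponents by Forni, Marmi and Matheus \cite{FMM}.

\smallskip
The Hamiltonian problem was solved by Forni \cite{F25}, using the para-differential method of Alazard and Shao \cite{AS}. He showed that, for every surface and almost every direction, $M_\xi$ persists on a subvariety of finite codimension of the space of Hamiltonians that are flat near the cone points. To our knowledge this is the best result to date. It involves an unspecified loss of derivatives, it gives only the order of growth of the codimension, and it does not say whether the surface persists for Hamiltonians off the subvariety.

\medskip
Let $(M,\omega)$ have genus $g\geq2$. Let $\Sigma$ be its set of cone points, $\sigma=\#\Sigma$ and $M^\circ=M\setminus\Sigma$. Fix a neighborhood $\cN$ of $\Sigma$ made of small discs. In flat coordinates $T^*M^\circ=M^\circ\times\R^2$, and the flat Hamiltonian is $H_0(x,p)=|p|^2/2$. H\"older norms $\|\cdot\|_\rho$ are taken in these coordinates (see \S\ref{sec:spaces}).

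A \emph{$C^r$ continuation} of $M_\xi$ for a Hamiltonian $H$ is a map
$$K(x)=(x+w(x),\,\xi+q(x)),\qquad w,q\in C^r,\quad w|_\Sigma=0,$$
which carries the translation vector field $X_\xi$ to the Hamiltonian vector field:
\begin{equation}\label{eq:inv}
X_\xi K=(\partial_pH,-\partial_xH)\circ K .
\end{equation}
Its \emph{size} is $\|w\|_r+\|q\|_r$, and is always assumed to be small.

Let $1=\lambda_1>\lambda_2\geq\dots\geq\lambda_{2g-1}>\lambda_{2g}=-1$ be the Kontsevich--Zorich exponents of the $SL(2,\R)$-orbit closure of $(M,\omega)$. Set
$$\Lambda=\{\lambda_i+j: 2\leq i\leq 2g-1,\ j\in\Z\},\qquad
h(r)=2(g+\sigma-2)+3\sum_{i=2}^{2g-1}\lceil r+\lambda_i\rceil .$$
For $r>1$ not in $\Lambda$, let $r_*$ be the largest element of $\Lambda\cup\{1\}$ below $r$. Thus $r-1<r_*<r$.

\begin{theorem}\label{thm:main}
Let $(M,\omega)$ be any translation surface of genus $g\geq2$. For almost every direction, every $\xi\neq0$ in that direction and every $r>1$ not in $\Lambda$, the following holds.
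\begin{enumerate}
\item[(a)] Let $\ell>r+3$. There are a space $W\subset C_c^\infty((M\setminus\overline\cN)\times\R^2)$ of dimension $h(r)$ and a constant $C$ with the following property. For every small $f\in C^\ell(M\times\R^2)$ there is $c\in W$ with $\|c\|_\ell\leq C\|f\|_\ell$ such that $H_0+f+c$ has a $C^r$ continuation of $M_\xi$ of size at most $C\|f\|_\ell$. Its image is the graph of a closed $1$-form of class $C^{r+1}$.
\item[(b)] Let $\ell>r_*+4$, and let $\delta_0>0$ be small enough. Near $0\in C^\ell(M\times\R^2)$, the set of all $f$ such that $H_0+f$ has a $C^r$ continuation of $M_\xi$ of size at most $\delta_0$ is a $C^1$ submanifold of codimension exactly $h(r)$. This continuation is unique. The same holds within the space of perturbations that vanish over $\cN$.
\item[(c)] If $2\leq\ell<r+3$, no finite dimensional space $W$ of smooth functions has the property in \textup{(a)}.
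\end{enumerate}
\end{theorem}

The thresholds in (a) are those of the torus. The perturbation need not vanish at $\Sigma$, and zero exponents are allowed. If no exponent vanishes and $r\geq2$ is an integer, then
$$h(r)=(6r+5)(g-1)+2(\sigma-1).$$
Part (b) applies whenever $\ell\geq r+4$. We do not know whether it remains true for $r+3<\ell\leq r_*+4$.

Unfolding a rational polygon, and cutting off the perturbation for large $|p|$, we obtain from (b) the following criterion.

\begin{corollary}
Let $P$ be a rational polygon whose unfolding has genus at least two, and let $\xi,r,\ell$ be as in Theorem~\ref{thm:main}\textup{(b)}. Consider metrics that are $C^\ell$-close to the flat one and equal to it near $\partial P$. Those whose billiard flow has a small $C^r$ continuation of $M_\xi$ are exactly the common zeros of $h(r)$ functions of class $C^1$.
\end{corollary}

The need for conditions on the perturbation does not come only from prescribing the dynamics. The next result answers the first question at the end of \cite{F25}, for translation surfaces.

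\begin{theorem}\label{thm:none}
Every translation surface of genus $g\geq2$ carries metrics, arbitrarily $C^\infty$-close to the flat one and equal to it on $\cN$, with the following property. No positive energy level of the geodesic flow contains an invariant surface homologous to the zero section. In particular none contains an invariant continuous graph.
\end{theorem}

As in \cite{AS,F25}, and in the spirit of H\"ormander \cite{Ho90}, we prove Theorem~\ref{thm:main} by replacing \eqref{eq:inv} with an equation that loses no derivatives. To reach all $r>1$, we build this equation from Kolmogorov's changes of variables, one for each dyadic scale, instead of from para-products. The Hamiltonian is smoothed at each scale, as in Moser's method \cite{Sa04}. We also need the linear theory in a sharp form for \emph{every} surface. We prove it in \S\ref{sec:CE}, combining the strategy of \cite{MMY05} with a theorem of Chaika and Eskin \cite{CE15}.

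\section{H\"older spaces and smoothing operators}\label{sec:spaces}

After a rotation and a rescaling we have $\xi=(1,0)$. Let $X,Y$ be the coordinate vector fields of the flat coordinates $(x_1,x_2)$, let $D=\nabla=(X,Y)$, and let $d(x)$ be the distance from $x$ to $\Sigma$.

The space $C^k$ consists of the functions on $M$ that are $C^k$ on $M^\circ$ and whose derivatives $X^iY^jF$, $i+j\leq k$, extend continuously to $M$. For $C^{k+\alpha}$ we require the top derivatives to be $\alpha$-H\"older for the flat distance. The subscript in $C^\rho_\Sigma$ means vanishing on $\Sigma$, and $C^{a-}=\bigcap_{\rho<a}C^\rho$. The spaces $C^\rho(M\times\R^2)$ are defined likewise, with bounded derivatives.

Near a cone point, a \emph{polynomial} is a polynomial in the developing map $\pi$, which is a branched cover of a disc. With this convention Taylor's formula holds at every point. The usual interpolation inequalities also hold, since each point is a vertex of an embedded flat triangle of fixed size.

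If $w\in (C^1_\Sigma)^2$ and $\|Dw\|_0\leq1/10$, then $|w|\leq d/10$, so $x+w(x)$ is well defined. The map $\id+w$ is a proper local diffeomorphism of $M^\circ$ homotopic to the identity. It is therefore a bi-Lipschitz homeomorphism of $M$ fixing $\Sigma$, and the chain rule applies in the spaces above.

\smallskip
Fix a small $\tau_0$, and put $\tau_n=2^{-n}\tau_0$ and $|F|_{k,\tau}=\max_{j\leq k}\tau^j\|D^jF\|_0$. A sequence of smooth functions $F_n$ has \emph{order $a$} if
$$|F_n|_{k,\tau_n}\leq C_k\tau_n^a\qquad\text{for all }k,n .$$
It has \emph{order $a^-$} if it has every order below $a$, and $O(\tau^{a-})$ has the analogous meaning. Suppose that $F_n$ depends on a parameter in a Banach space. It has order $a$ \emph{with variation} if this dependence is $C^1$ with values in every $C^k$, and if both $F_n$ and its derivatives $\dot F_n$ along unit vectors have order $a$, uniformly. The following rules are standard.
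\begin{enumerate}
\item[(O1)] Orders add under products, and $D$ lowers the order by one. If $F_n$ has order $a$ and $D\Phi_n$ has order $0$, then $F_n\circ\Phi_n$ has order $a$.
\item[(O2)] If $F_n$ has order $a>0$, the partial sums of $\sum F_n$ have order $0$. The series converges in $C^\rho$ for $\rho<a$, and its sum is in $C^a$ if $a\notin\Z$.
\item[(O3)] Let $F_n$ have order $0$. If $\|F_n\|_0=O(\tau_n^a)$, then $F_n$ has order $a^-$, by interpolation. Hence $\|F-F_n\|_0=O(\tau_n^a)$ implies $F\in C^{a-}$.
\end{enumerate}

\begin{lemma}\label{lem:transport}
Let $v_n\in(C^\infty_\Sigma)^2$ have order $r>1$, with $\|Dv_n\|_0\leq1/10$, and let $\psi_n=\id+v_n$.
\begin{enumerate}
\item[(i)] If $F_n$ has order $a$, then $F_n\circ\psi_n-F_n$ has order $a+r-1$.
\item[(ii)] Let $F_{n+1}=F_n\circ\psi_n+R_n$, with $F_0$ smooth and $R_n$ of order $a>1$. Then $F_n$ and $DF_n$ have order $0$, and $F_{n+1}-F_n$ has order $\min(a,r)$.
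\end{enumerate}
Both statements also hold with variation.
\end{lemma}

\begin{proof}
Part (i) follows from
\begin{equation}\label{eq:diff}
F\circ\psi_n-F=\int_0^1\big(DF\circ(\id+tv_n)\big)\,v_n\,dt .
\end{equation}
For (ii) let $m_k(n)=\|D^kF_n\|_0$. By the chain rule,
$$m_k(n+1)\leq(1+C\tau_n^{r-1})^km_k(n)+C_k\sum_{1\leq j<k}m_j(n)\tau_n^{r-1+j-k}+C_k\tau_n^{a-k}.$$
Induction on $k\geq1$ gives $m_k(n)\leq C_k\tau_n^{1-k}$, so $DF_n$ has order $0$. The other claims follow from \eqref{eq:diff} and (O2). The variation of $F_n\circ\psi_n$ is $\dot F_n\circ\psi_n+(DF_n\circ\psi_n)\dot v_n$. This gives (i) with variation. It also shows that in (ii) the sequence $\dot F_n$ obeys a recursion of the same form, with a source term of order $\min(a,r)>1$.
\end{proof}

Fix a large integer $L$. Let $\varphi_\tau=\tau^{-2}\varphi(\cdot/\tau)$ be a smooth kernel, supported in the disc of radius $\tau$, that reproduces polynomials of degree at most $L$. Let $\chi_\tau=\chi(d/\tau)$, where $\chi$ is smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Writing $\pi_*$ for the average over the fibers of $\pi$, we define
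$$S_\tau F=(1-\chi_\tau)\,\varphi_\tau*F+\chi_\tau\,\pi^*(\varphi_\tau*\pi_*F).$$
The value $S_\tau F(x)$ depends only on $F|B(x,\tau)$ if $d(x)\geq3\tau$, and otherwise only on $F|B(P,4\tau)$, where $P$ is the nearest cone point. Polynomials of degree at most $L$ are reproduced. So Taylor's formula gives, for $0\leq\rho\leq L$,
\begin{equation}\label{eq:S}
\begin{gathered}
|S_\tau F|_{k,\tau}\leq C_k\|F\|_0,\qquad |S_\tau F-S_{2\tau}F|_{k,\tau}\leq C_k\tau^\rho\|F\|_\rho,\\
|F-S_\tau F|_{k,\tau}\leq C\tau^\rho\|F\|_\rho\quad(k\leq\rho).
\end{gathered}
\end{equation}
On $M\times\R^2$ we also convolve in $p$. We shall need a criterion of Campanato type.

\begin{lemma}\label{lem:camp}
Let $F$ be continuous and $a>0$. Suppose that, whenever $\tau\leq\tau_0$ and $d(x)\geq3\tau$, the function $F$ is within $\delta\tau^a$ of a polynomial of degree at most $L$ on $B(x,\tau)$. Then $\|F\|_\rho\leq C_\rho(\delta+\|F\|_0)$ for all $\rho<a$.
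\end{lemma}

\begin{proof}
Cover the annulus $\tau\leq d\leq4\tau$ about a cone point $P$ by boundedly many well overlapping discs of radius $\tau/3$. The polynomials of neighboring discs differ by $O(\delta\tau^a)$ on $B(P,4\tau)$. Hence a single polynomial $\Pi_\tau$ approximates $F$ to this accuracy on the annulus. For the same reason $\Pi_\tau-\Pi_{\tau/2}=O(\delta\tau^a)$ on $B(P,4\tau)$. Summing over dyadic scales, $F-\Pi_\tau=O(\delta\tau^a)$ on all of $B(P,4\tau)$. Thus $\|F-S_\tau F\|_0=O(\delta\tau^a)$, and (O3) applies.
\end{proof}

\section{The cohomological equation on translation surfaces}\label{sec:CE}

Let $M_t$ be the surface with flat coordinates $(e^{-t}x_1,e^tx_2)$. We use the following form of \cite[Theorems 1.1 and 1.2]{CE15}. The inequality $\lambda_2<1$ is due to Forni \cite{F02}, and $\lambda_{2g+1-i}=-\lambda_i$ by symplecticity.

\begin{theorem}[Chaika--Eskin]\label{thm:CE}
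For every translation surface and almost every direction, taken as the horizontal one, the following holds. There are times $0=t_0<t_1<\cdots$, with $t_{j+1}-t_j\geq1$ and $t_{j+1}/t_j\to1$, such that the surfaces $M_{t_j}$ stay in a compact subset of the stratum. Put $T_j=e^{t_j}$, and let $\|\cdot\|_j$ be the Hodge norm of $M_{t_j}$. Then $H^1(M;\R)$ has a basis $c_1,\dots,c_{2g}$, with $c_{2g}=[dx_2]$, such that, uniformly in the coefficients,
\begin{equation}\label{eq:osel}
\Big\|\sum a_ic_i\Big\|_j=T_j^{o(1)}\max_i|a_i|\,T_j^{\lambda_i}.
\end{equation}
\end{theorem}

We fix such a direction from now on. There is no horizontal saddle connection, so the horizontal flow is minimal \cite{Ke75} and continuous invariant functions are constant. For $\rho>-1$ put
$$\nu(\rho)=\sum_{i=2}^{2g-1}\#\{j\in\Z:0\leq j<\rho+\lambda_i\}.$$
For $\rho>0$, let $\cD^{\rho,\rho'}$ be the Banach space of all $v\in C^\rho_\Sigma$ with $Xv\in C^{\rho'}$.

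\begin{theorem}\label{thm:lin}
Let $\rho>0$, $\rho\notin\Lambda\cup\Z$ and $\rho'>\rho+1$. Then $X:\cD^{\rho,\rho'}\to C^{\rho'}$ is injective, and its range has a complement of dimension $\sigma+\nu(\rho)$ contained in $C_c^\infty(M\setminus\overline\cN)$.
\end{theorem}

In particular this operator is Fredholm. Comparing codimensions, we see that $\cD^{\rho,\rho'}$ does not change, up to equivalence of norms, when $\rho<\rho'-1$ moves in an interval disjoint from $\Lambda\cup\Z$.

\smallskip
For a polygonal path $\gamma$, let $|\gamma|_j$ be the least number of straight segments of length at most one in $M_{t_j}$ into which it can be cut. Then $|\gamma|_j$ and $|\gamma|_{j+1}$ agree up to a factor $T_j^{o(1)}$. We call $\gamma$ \emph{$j$-bounded} if $|\gamma|_j$ is less than a fixed large constant. By compactness:
\begin{itemize}
\item any two points are joined by a $j$-bounded path;
\item $H_1(M;\Z)$ has a basis of $j$-bounded loops made of horizontal and vertical segments, and $\|c\|_j$ is comparable to the largest period of $c$ on this basis;
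\item $|c(\gamma)|\leq C|\gamma|_j\|c\|_j$ for every loop $\gamma$.
\end{itemize}
Represent each $c\in H^1(M;\R)$ by a closed form $\theta_c$, linear in $c$ and compactly supported in $M\setminus\overline\cN$. Let
$$E_\rho=\operatorname{span}\{c_i: i<2g,\ \lambda_i>-\rho\}.$$
For $\rho>0$, let $B^\rho$ be the space of continuous functions of the form $Xv$ with $v\in C^\rho$. For $-1<\rho<0$, let $B^\rho$ be the space of continuous functions whose integrals on horizontal segments of length at most $T$ are $O(T^{-\rho})$ for $T\geq1$. In both cases the elements of $B^\rho$ have zero mean.

\begin{lemma}\label{lem:tri}
Let $-1<\rho<\rho_1$, with $\rho<1$ and $\rho\notin\Lambda\cup\Z$. Let $F$ be continuous. Suppose that $|\int_{\partial\Delta}F\,dx_1|\leq CT_j^{-\rho_1}$ for all $j$ and all flat triangles $\Delta$ of diameter at most one in $M_{t_j}$. Then $F-\theta_c(X)\in B^\rho$ for some $c\in E_\rho$.
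\end{lemma}

\begin{proof}
We may assume that $[\rho,\rho_1]$ misses $\Lambda\cup\Z$. Triangulate $M_{t_j}$ by such triangles, with their number and shapes bounded independently of $j$. The cochain obtained by integrating $F\,dx_1$ on edges has coboundary $O(T_j^{-\rho_1})$. There are finitely many combinatorial types, so it is within $O(T_j^{-\rho_1})$ of a cocycle, whose class we call $c^j$. A loop $\gamma$ can be pushed onto the edges across $O(|\gamma|_j)$ triangles. Hence
$$\Big|\int_\gamma F\,dx_1-c^j(\gamma)\Big|\leq C|\gamma|_jT_j^{-\rho_1}.$$
It follows that $\|c^{j+1}-c^j\|_j\leq T_j^{-\rho_1+o(1)}$. By \eqref{eq:osel}, the $i$-th coordinate of $c^{j+1}-c^j$ is at most $T_j^{-\rho_1-\lambda_i+o(1)}$ in absolute value. If $\lambda_i>-\rho_1$, the $i$-th coordinate of $c^j$ converges at this rate. Otherwise it obeys this same bound. So there is $c\in E_\rho$ with $\|c^j-c\|_j\leq T_j^{-\rho_1+o(1)}$.

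Put $F'=F-\theta_c(X)$. Since $\theta_c(X)dx_1=\theta_c-\theta_c(Y)dx_2$ and $\int_\gamma|dx_2|\leq|\gamma|_j/T_j$, we get
$$\Big|\int_\gamma F'dx_1\Big|\leq|\gamma|_jT_j^{-\rho_1+o(1)}\qquad\text{for every loop }\gamma .$$
Given points $x,x'$, let $I_j$ be the integral of $F'dx_1$ on a $j$-bounded path from $x$ to $x'$. Both $I_{j+1}-I_j$ and the effect on $I_j$ of changing the path are at most $T_j^{-\rho_1+o(1)}$. If $\rho_1<0$, summation gives $|I_j|\leq T_j^{-\rho_1+o(1)}$, so $F'\in B^\rho$.

If $\rho_1>0$, then $I_j$ converges. The limit is additive, so it equals $v(x')-v(x)$ for some function $v$. A horizontal segment is $j$-bounded for all large $j$, so $Xv=F'$. A vertical segment of length $\tau$ is $j$-bounded for some $j$ with $T_j=\tau^{-1+o(1)}$, and on it $I_j=0$. So $v$ varies by at most $\tau^{\rho_1-o(1)}$ along it. Thus $v\in C^\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
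We first observe that
\begin{equation}\label{eq:indep}
c\in E_\rho\ \text{ and }\ \theta_c(X)\in B^\rho\quad\Longrightarrow\quad c=0 .
\end{equation}
Indeed, integration on the $j$-bounded basis gives $\|c\|_j=O(T_j^{-\min(\rho,1)})$. For $\rho<0$ this is immediate. For $\rho>0$ write $\theta_c(X)=Xv$, and note that the increments of $v$ on the horizontal sides of a loop cancel those on its vertical sides. Now apply \eqref{eq:osel}.

We construct, for $\rho>-1$ not in $\Lambda\cup\Z$, a space $W_\rho\subset C_c^\infty(M\setminus\overline\cN)$ of dimension $1+\nu(\rho)$, locally constant in $\rho$, such that
$$W_\rho\cap B^\rho=0,\qquad C^{\rho'}\subset B^\rho+W_\rho\quad\text{for all }\rho'>\rho+1 .$$
For $\rho<0$ take $W_\rho=\{\theta_c(X):c\in E_\rho\}$. A function in $C^{\rho'}$ satisfies the hypothesis of Lemma~\ref{lem:tri} with $\rho_1=\min(\rho',1)-1$. Together with \eqref{eq:indep} this settles the case $\rho<0$.

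Let $\rho>0$, and suppose that $W_{\rho-1}$ has been constructed. Its functions of zero mean form a subspace $W'$ of dimension $\nu(\rho-1)$. By de Rham's theorem with compact supports, each $\zeta\in W'$ can be written as $\zeta=Y\zeta'-X\zeta''$, with $\zeta',\zeta''\in C_c^\infty(M\setminus\overline\cN)$ linear in $\zeta$. Define
$$W_\rho=\{\zeta'+\theta_c(X):\zeta\in W',\ c\in E_\rho\}.$$

Let $F\in C^{\rho'}$. The function $YF$ has zero mean. So after subtracting some $\zeta'$ from $F$ we have $YF\in B^{\rho_1-1}$, for some $\rho_1$ slightly larger than $\rho$. If $\rho<1$, Stokes' theorem shows that Lemma~\ref{lem:tri} applies. If $\rho>1$, then $YF=Xb$ with $b\in C^{\rho-1}$, and the form $F\,dx_1+b\,dx_2$ is closed. It equals $\theta_c+\kappa\,dx_2+dv$ with $c\in E_\rho$, $\kappa\in\R$ and $v\in C^\rho$. In both cases $F\in B^\rho+W_\rho$.

Next suppose that $F=\zeta'+\theta_c(X)$ equals $Xv$ with $v\in C^\rho$. We claim that $YF\in B^{\rho_2-1}$ for $\rho_2$ slightly less than $\rho$. This is clear if $\rho>1$. If $\rho<1$, cut a horizontal segment of length at most $T_j$ into boundedly many pieces, each a side of a rectangle of height comparable to $1/T_j$ with no cone point inside. The integral of $YF$ over such a rectangle is an alternating sum of the values of $v$ at the corners, and is $O(T_j^{-\rho})$. As $F$ is smooth, the integral of $YF$ along the piece is then $O(T_j^{1-\rho})$, which proves the claim.

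Since $YF=\zeta+X(\zeta''+\theta_c(Y))$, we get $\zeta=0$, and then $c=0$ by \eqref{eq:indep}. Hence $W_\rho\cap B^\rho=0$ and $\dim W_\rho=\nu(\rho-1)+\dim E_\rho=1+\nu(\rho)$.

Finally, solutions of $Xv=F$ are unique up to constants. Requiring $v|_\Sigma=0$ therefore imposes $\sigma-1$ further conditions. We add to $W_\rho$ the functions $X\kappa_P$ for all cone points $P$ but one, where $\kappa_P$ is smooth, equal to $1$ near the component of $\overline\cN$ containing $P$, and to $0$ near the others.
\end{proof}

The commutator of $S_\tau$ with $X$ is too large for our purposes, by two powers of $\tau$. We reduce it by spreading it along the flow.

\begin{lemma}\label{lem:chord}
There is $T(\tau)=\tau^{-1+o(1)}$ such that, for small $\tau$, every horizontal segment of length at most $2T(\tau)$ meets $\{d\leq3\tau\}$ in at most one chord, of length at most $6\tau$.
\end{lemma}

\begin{proof}
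By Theorem~\ref{thm:CE}, the shortest saddle connection of $M_t$ has length $e^{-o(t)}$. Suppose that the endpoints of a horizontal segment of length $T>6\tau$ both lie in $\{d\leq3\tau\}$. Joining them to $\Sigma$, we obtain a path between cone points with non-zero holonomy. Its length in $M_t$, for $e^{2t}=T/\tau$, is $O(\sqrt{T\tau})$. Hence $T\geq\tau^{-1+o(1)}$. On segments of length at most $6\tau$ near a cone point, $d$ is convex.
\end{proof}

\begin{lemma}\label{lem:adapted}
There are linear operators $\tilde S_\tau:C^1_\Sigma\to C^\infty_\Sigma$ such that, for $1\leq\rho\leq L$,
$$|\tilde S_\tau v-S_\tau v|_{k,\tau}\leq C_k\tau^\rho\|v\|_\rho,\qquad
|X\tilde S_\tau v-S_\tau Xv|_{k,\tau}\leq C_k\frac{\tau^\rho}{T(\tau)}\|v\|_\rho .$$
\end{lemma}

\begin{proof}
Let $S^\circ_\tau v$ be obtained from $S_\tau v$ by subtracting $(S_\tau v)(P)\chi_\tau$ near each cone point $P$. The function $F=XS^\circ_\tau v-S_\tau Xv$ is supported in $\{2\tau\leq d\leq3\tau\}$. It vanishes near $P$ if $v$ is there a polynomial of degree at most $L$. Hence $|F|_{k,\tau}\leq C_k\tau^{\rho-1}\|v\|_\rho$.

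Using a cut-off at scale $\tau$, write $F=F_++F_-$, with $F_\pm$ supported where the horizontal coordinate of $\pi$ satisfies $\pm x_1\geq-\tau$. Let $T=T(\tau)$. By Lemma~\ref{lem:chord}, the support of $F_\pm$ stays at distance at least $\tau$ from $\Sigma$ under the horizontal flow for times $\pm t$, $0\leq t\leq T$. So the translates $F_\pm^t(x)=F_\pm(x\mp t\xi)$ are well defined and smooth. Put
$$\zeta=\int_0^T\Big(1-\frac tT\Big)(F_+^t-F_-^t)\,dt,\qquad\text{so that}\qquad
X\zeta=F-\frac1T\int_0^T(F_+^t+F_-^t)\,dt .$$
By the same lemma, each point lies in the support of $F_\pm^t$ for a set of times of measure at most $6\tau$. Therefore $\tilde S_\tau v=S_\tau^\circ v-\zeta$ has the required properties.
\end{proof}

The \emph{pieces} of $v\in C^\rho_\Sigma$ are $v_0=\tilde S_{\tau_0}v$ and $v_n=(\tilde S_{\tau_n}-\tilde S_{\tau_{n-1}})v$. They sum to $v$. By \eqref{eq:S} and Lemma~\ref{lem:adapted}, for $\rho>1$ and $\rho,\rho'\leq L$,
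\begin{equation}\label{eq:pieces}
v\in\cD^{\rho,\rho'}\ \Longrightarrow\ v_n\text{ has order }\rho\ \text{ and }\ Xv_n\text{ has order }\min(\rho',\rho+1)^-.
\end{equation}

\section{Multi-scale linearization}\label{sec:multi}

In this section and the next, $r>1$ is not in $\Lambda\cup\Z$, and $\ell>r+3$. Put $\beta=\min(r-1,1)$. Choose $0<\eps<\beta/10$ so small that $[r-\eps,r+5\eps]$ misses $\Lambda\cup\Z$, that $\ell>r+3+5\eps$, and that $\ell>r+4+5\eps$ if $\ell>r+4$. Put $k_0=\lceil r\rceil+5$, and take $L>\max(\ell+1,\,k_0(r+4)/\eps)$.

For $f\in C^\ell$ let
$$f_0=S_{\tau_0}f,\qquad f_n=(S_{\tau_n}-S_{\tau_{n-1}})f,\qquad H^n=H_0+\sum_{m<n}f_m .$$
The sequence $f_n$ has order $\ell$. By (O2), the derivatives of $H^n-H_0$ of order at most three have order $0$.

Let $\Theta$ be a space of closed forms, compactly supported in $M^\circ$, that represents $H^1(M,\Sigma;\R)$. Its dimension is $2g+\sigma-1$. We identify $1$-forms with $\R^2$-valued functions. Our parameters are
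\begin{equation}\label{eq:param}
(f,\theta,E,u,v)\in C^\ell\times\Theta\times\R\times C^{s+1}_\Sigma\times(C^r_\Sigma)^2,\qquad s>1 .
\end{equation}
They range in a bounded set, and $\|v\|_r$ is small. Let $u_n,v_n$ be the pieces of $u,v$, and let $\psi_n=\id+v_n$. Define embeddings $K_n=(\phi_n,p_n)$ by $K_0=(\id,\xi+\theta)$ and
$$K_{n+1}=(\phi_n,\ p_n+J_n^{-T}\nabla u_n)\circ\psi_n,\qquad J_n=D\phi_n .$$
The image of $K_n$ is the graph of a closed form:
\begin{equation}\label{eq:graph}
p_n\circ\phi_n^{-1}=\xi+\theta+dU_n,\qquad U_n=\sum_{m<n}u_m\circ\phi_m^{-1}.
\end{equation}
The failure of $K_n$ to be invariant for $H^n$ is measured by the \emph{defect} $e_n=(e_n^0,e_n^1)$, where
$$e_n^0=H^n\circ K_n-\tfrac12-E,\qquad e_n^1=J_n^{-1}(\partial_pH^n)\circ K_n-\xi .$$
We also set
$$A_n(t)=J_n^{-1}\,\partial_p^2H^n(\phi_n,p_n+tJ_n^{-T}\nabla u_n)\,J_n^{-T},$$
$$A_n=\int_0^1A_n(t)\,dt,\qquad Q_n=\int_0^1(1-t)A_n(t)\,dt .$$

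\begin{lemma}\label{lem:K}
Write $\phi_n=\id+w_n$. The sequences $w_n$, $p_n$, $Dw_n$, $Dp_n$, $J_n^{-1}$, $e_n$, $A_n$, $Q_n$ have order $0$ with variation. The differences $w_{n+1}-w_n$, $p_{n+1}-p_n$ and $A_{n+1}-A_n$ have orders $r$, $\min(r,s)$ and $\beta$ respectively. In particular $K_n$ converges in $C^1$ to an embedding $K=(\phi,p)$.
\end{lemma}

\begin{proof}
We have $w_{n+1}=w_n\circ\psi_n+v_n$, so Lemma~\ref{lem:transport} applies to $w_n$. It gives $\|Dw_n\|_0\leq C\|v\|_r$, hence $J_n^{-1}$ has order $0$. The same lemma then applies to $p_n$, with a source term of order $s$. The other claims follow from (O1), since they involve at most three derivatives of $H^n$.
\end{proof}

\begin{lemma}\label{lem:id}
The defects satisfy $e_{n+1}=e_n+G_n(e_n)$, where for $e=(e^0,e^1)$
$$G_n(e)=\big(Xu_n+a_n^0+R_n^0(e),\ \ -Xv_n+A_n\nabla u_n+a_n^1+R_n^1(e)\big).$$
Here $a_n^0=f_n\circ K_{n+1}$, $a_n^1=J_{n+1}^{-1}(\partial_pf_n)\circ K_{n+1}$, and
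\begin{align*}
R_n^0(e)&=(e^0+Xu_n)\circ\psi_n-(e^0+Xu_n)+\big(e^1\cdot\nabla u_n+Q_n(\nabla u_n,\nabla u_n)\big)\circ\psi_n,\\
R_n^1(e)&=(D\psi_n)^{-1}\big((e^1+A_n\nabla u_n)\circ\psi_n-Xv_n\big)-(e^1+A_n\nabla u_n-Xv_n).
\end{align*}
The terms $a_n^0$ and $a_n^1$ have orders $\ell$ and $\ell-1$, and orders one less with variation. If $e^0$ and $Xu_n$ have order $s_0$, and $e^1$, $\nabla u_n$ and $Xv_n$ have order $s_1$, then
\begin{equation}\label{eq:R}
R^0_n(e)\text{ has order }\min(s_0+\beta,2s_1),\qquad R^1_n(e)\text{ has order }s_1+\beta .
\end{equation}
This last statement also holds with variation.
\end{lemma}

\begin{proof}
By Taylor's formula, adding $J_n^{-T}\nabla u_n$ to $p_n$ changes the defect for $H^n$ into
$$\big(e_n^0+(\xi+e_n^1)\cdot\nabla u_n+Q_n(\nabla u_n,\nabla u_n),\ \ e_n^1+A_n\nabla u_n\big).$$
Since $(D\psi_n)\xi=\xi+Xv_n$, composing an embedding with $\psi_n$ changes a defect $(e^0,e^1)$ into $\big(e^0\circ\psi_n,\,(D\psi_n)^{-1}(e^1\circ\psi_n-Xv_n)\big)$. Passing from $H^n$ to $H^{n+1}$ adds $(a_n^0,a_n^1)$. This proves the identity. The orders follow from (O1) and Lemmas~\ref{lem:transport} and~\ref{lem:K}.
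\end{proof}

We want to solve $\lim e_n=0$. Away from a solution the defects do not decay, so they cannot be inserted in $G_n$. We therefore introduce a decaying copy $\tilde e=(\tilde e_n)$ of them as an additional unknown. It lies in the Banach space $\mathcal Y$ of sequences of continuous functions with norm
$$\sup_n\big(\tau_n^{-(r+3-\eps)}\|\tilde e_n^0\|_0+\tau_n^{-(r+1-\eps)}\|\tilde e_n^1\|_0\big).$$
The full unknown is $z=(\theta,E,u,v,\tilde e)$, in the space
$$\cZ=\Theta\times\R\times\cD^{r+2+2\eps,\,r+3+3\eps}\times(\cD^{r,\,r+1+\eps})^2\times\mathcal Y .$$
Let $S_n'$ be the smoothing operator at the slightly finer scale $\tau_n^{1+\eps/k_0}$, and put $\hat e_n=S_n'\tilde e_n+(I-S_n')e_n$. We define
\begin{equation}\label{eq:F}
\cF(f,z)=\Big(e_0+\sum_{n\geq0}G_n(\hat e_n),\ \ \Big(\tilde e_n+\sum_{m\geq n}G_m(\hat e_m)\Big)_{n\geq0}\Big),
\end{equation}
with values in $\cZ'=\big(C^{r+3+3\eps}\times(C^{r+1+\eps})^2\big)\times\mathcal Y$.

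\begin{proposition}\label{prop:F}
The map $\cF$ is defined near the origin of $C^\ell\times\cZ$, and $\cF(0,0)=0$.
\begin{enumerate}
\item[(i)] It has the form $\cF(f,z)=\cF(0,z)+\mathcal G(z)f$, where $\mathcal G(z)$ is linear and uniformly bounded. For fixed $f$, the map $z\mapsto\mathcal G(z)f$ is continuous and has precompact range.
\item[(ii)] It is of class $C^1$ on $C^{\ell+1}\times\cZ$, and on $C^\ell\times\cZ$ if $\ell>r+4$. The first component of its differential at the origin is
$$\mathcal L(\theta,E,u,v)+\big(f(\cdot,\xi),\partial_pf(\cdot,\xi)\big),$$
where $\mathcal L(\theta,E,u,v)=\big(\theta(X)-E+Xu,\ \theta+\nabla u-Xv\big)$. The second component is $\tilde e$ plus a bounded linear function of the other variables.
\item[(iii)] If $\cF(f,z)=0$, then $K$ is a $C^r$ continuation for $H_0+f$ of size at most $C\|z\|$. Its image is the graph of a closed form of class $C^{r+1}$.
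\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:pieces}, the sequences $Xu_n$, $\nabla u_n$ and $Xv_n$ have orders $r+3$, $r+1+2\eps$ and $r+1-\eps$. Since $e_n$ has order $0$, \eqref{eq:S} gives
$$|S_n'\tilde e_n^i|_{k_0,\tau_n}\leq C\tau_n^{-\eps}\|\tilde e_n^i\|_0,\qquad
|(I-S_n')e_n|_{k_0,\tau_n}\leq C\tau_n^{-\eps+\eps L/k_0}\leq C\tau_n^{r+3},$$
and likewise for the variations. So $\hat e_n^0$ and $\hat e_n^1$ satisfy the bounds of orders $r+3-2\eps$ and $r+1-2\eps$ up to $k_0$ derivatives. Only these derivatives are used below. By \eqref{eq:R}, the terms $R^0_n(\hat e_n)$ and $R_n^1(\hat e_n)$ then satisfy the bounds of orders $r+3+5\eps$ and $r+1+5\eps$, with variation, up to $k_0-1$ derivatives.

The terms $(Xu_n,-Xv_n)$ sum to $(Xu,-Xv)$, and their tails lie in $\mathcal Y$. They contribute a bounded linear map to \eqref{eq:F}. Every other term of $G_n$ has order strictly larger than the exponents that define $\cZ'$. These terms therefore contribute a series that converges uniformly in $\cZ'$. Each summand of this series is a compact map, is of class $C^1$, and is affine in $f$. This proves (i).

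If $\ell>r+4$, or if $f$ ranges in $C^{\ell+1}$, the series of derivatives also converges uniformly, by Lemma~\ref{lem:id}. Thus $\cF$ is $C^1$. At the origin $A_n=I$, and $R_n^0,R_n^1$ vanish together with their first derivatives. Moreover $e_0=(\theta(X)+|\theta|^2/2-E,\ \theta)$. This gives (ii).

If $\cF(f,z)=0$, then $\tilde e_0=e_0$ and $\tilde e_{n+1}=\tilde e_n+G_n(\hat e_n)$. When $\tilde e_n=e_n$ we have $\hat e_n=e_n$. So $\tilde e_n=e_n$ for all $n$, by induction and Lemma~\ref{lem:id}. Hence $e_n\to0$. With $H=H_0+f$, this means that $H\circ K$ is constant and $X\phi=\partial_pH\circ K$.

The sequence $u_m\circ\phi_m^{-1}$ has order $r+2$, so by \eqref{eq:graph} the closed form $\eta=p\circ\phi^{-1}$ is of class $C^{r+1}$. Differentiating the identity $H(x,\eta(x))=\text{const}$, and using the symmetry of $D\eta$, we obtain $Xp=-\partial_xH\circ K$. The bound on the size follows from Lemma~\ref{lem:K}, because $K_n=(\id,\xi)$ when $z=0$.
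\end{proof}

\section{Solution of the multi-scale equation}

\begin{lemma}\label{lem:index}
There is a space $W\subset C_c^\infty((M\setminus\overline\cN)\times\R^2)$ of dimension $h(r)$ such that the differential of $\cF$ at the origin restricts to an isomorphism $W\times\cZ\to\cZ'$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal L(\theta,E,u,v)=0$, and let $\alpha=\theta+du$. Then $\alpha(X)=E$ and $X\alpha(Y)=Y\alpha(X)=0$, so $\alpha$ has constant coefficients. As $\alpha=Xv$ has zero mean, $\alpha=0$. The relative periods of $\theta$ vanish, so $\theta=0$. It follows that $E$, $u$ and $v$ vanish. Thus $\mathcal L$ is injective.

In the variables $(u,v)$ the operator $\mathcal L$ is triangular. By Theorem~\ref{thm:lin}, the range of this restriction has a complement of dimension $3\sigma+\nu(r+2)+2\nu(r)$, made of smooth functions supported off $\overline\cN$. The variables $(\theta,E)$ lower the codimension by $2g+\sigma$. Since $\nu(r+2)=\nu(r)+4g-4$ and $\nu(r)=\sum_{i=2}^{2g-1}\lceil r+\lambda_i\rceil$, the range of $\mathcal L$ has codimension
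$$3\nu(r)+2g+2\sigma-4=h(r).$$
It has a complement inside the previous one. To each element $(\zeta^0,\zeta^1)$ of this complement we associate the Hamiltonian $\zeta^0(x)+\zeta^1(x)\cdot(p-\xi)$, multiplied by a fixed cut-off equal to $1$ near $p=\xi$. These Hamiltonians form $W$.
\end{proof}

The next proposition shows that every small continuation is found by our equation. The difficulty is that $\cZ$ demands two more derivatives of $u$ than the conjugacy has. They are supplied by the twist condition.

\begin{proposition}\label{prop:converse}
Let $\delta$ be small and $\|f\|_\ell\leq\delta$. Let $K^*=(\phi^*,p^*)$ be a $C^r$ continuation for $H=H_0+f$ of size at most $\delta$. Then there is $z\in\cZ$ with $\|z\|\leq C\delta$, $\cF(f,z)=0$ and $K=K^*$.
\end{proposition}

\begin{proof}
All the norms and order constants that we estimate below are $O(\delta)$. For the a priori bounds of order $0$ used in (O3), this holds because the sequences concerned have order $0$ with variation and vanish when the parameters \eqref{eq:param} do.

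\smallskip
\emph{Step 1: the parameters.} The function $H\circ K^*$ is invariant, hence equal to a constant $\frac12+E$. The tangent planes of the image of $K^*$ contain the non-zero Hamiltonian vector field and lie in $\ker dH$, so they are Lagrangian. Therefore
$$p^*\circ(\phi^*)^{-1}=\xi+\theta+dU^*,\qquad\theta\in\Theta,\quad U^*\in C^{r+1}_\Sigma .$$
We have $\phi-\id-v=\sum_n(w_n\circ\psi_n-w_n)$. By \eqref{eq:diff}, Lemma~\ref{lem:K} and (O2), this map of $v$ has Lipschitz constant $O(\delta)$ on a ball of radius $O(\delta)$ in $(C^r_\Sigma)^2$. The contraction principle gives $v$ with $\phi=\phi^*$.

For $u\in C^r_\Sigma$, the functions $V_n=U_n\circ\phi_n$ satisfy $V_{n+1}=(V_n+u_n)\circ\psi_n$. By Lemma~\ref{lem:transport} and \eqref{eq:diff}, the linear operator $u\mapsto\lim V_n$ on $C^r_\Sigma$ is within $O(\delta)$ of the identity. So there is $u\in C^r_\Sigma$ with $U^*=\sum_mu_m\circ\phi_m^{-1}$.

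Suppose that $u\in C^{a-}$ for some $a\geq r$. For $m\geq n$ the map $\phi_m^{-1}\circ\phi_n$ moves points by $O(\tau_n^r)$. Hence
$$U^*\circ\phi_n-V_n=\sum_{m\geq n}u_m+O(\tau_n^{(r+a-1)-}).$$
Thus $u$ is within $O(\tau_n^{\min(r+a-1,\,r+1)-})$ of $\sum_{m<n}u_m-V_n+(S_{\tau_n}U^*)\circ\phi_n$, which has order $0$. By (O3) we may replace $a$ by $\min(a+r-1,r+1)$. After finitely many steps, $u\in C^{(r+1)-}$. Now Lemmas~\ref{lem:K} and~\ref{lem:id} apply. We have $K=K^*$, and therefore $e_n\to0$ uniformly.

\smallskip
\emph{Step 2: the defects.} Assume that $u\in C^{(s+1)-}$, where $r\leq s\leq r+1$, and put $\bar s=\min(2s,s+2)$. We claim that
\begin{align}
&e_n^1\text{ and }Xv_n\text{ have order }s^-,&& Xv-\textstyle\sum_nA_n\nabla u_n\in C^{(s+\beta)-},\label{eq:b1}\\
&e_n^0\text{ and }Xu_n\text{ have order }\bar s^{\,-},&& Xu\in C^{\min(\bar s+\beta,\,2s,\,\ell)-}.\label{eq:b2}
\end{align}
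Suppose that $Xv_n$ has order $s_1^-$ with $0<s_1\leq s$. This is true for $s_1=r-1$. Solving the identity of Lemma~\ref{lem:id} for $e_n^1$ gives
$$\|e_n^1\|_0\leq(1+C\tau_n^{r-1})\|e_{n+1}^1\|_0+O(\tau_n^{s_1-}).$$
Since $e^1_n\to0$, it follows from (O3) that $e_n^1$ has order $s_1^-$. Summing the identity over $n$, and using \eqref{eq:R} and $\ell-1>s+\beta$, we get
$$Xv-\sum A_n\nabla u_n=\theta+\sum\big(a_n^1+R_n^1(e_n)\big)\in C^{(s_1+\beta)-}.$$
By \eqref{eq:pieces} we may replace $s_1$ by $\min(s_1+\beta,s)$. Iteration proves \eqref{eq:b1}.

Next suppose that $Xu_n$ has order $s_0^-$ with $s\leq s_0\leq\bar s$. This is true for $s_0=s$. Then $\|e_n^0\|_0\leq\|e^0_{n+1}\|_0+O(\tau_n^{s_0-})$, so $e_n^0$ has order $s_0^-$. Summation gives
$$Xu=-e_0^0-\sum\big(a_n^0+R_n^0(e_n)\big)\in C^{\min(s_0+\beta,\,2s,\,\ell)-}.$$
By \eqref{eq:pieces} we may replace $s_0$ by $\min(s_0+\beta,\bar s)$. Iteration proves \eqref{eq:b2}.

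\smallskip
\emph{Step 3: the twist.} Keep the assumption of Step 2, with $s<r+1$, and put $b=\nabla u$. Let $\mu$ be a signed measure of total variation at most one on the disc of radius $\tau$, annihilating the polynomials of degree at most $L$. For $d(x)>\tau$ put $F^\mu(x)=\int F(x+y)\,d\mu(y)$. This operation commutes with $X$, and $|F^\mu|\leq C\tau^\rho\|F\|_\rho$ for $\rho\leq L$.

Let $A=\lim A_n$, which is uniformly close to $I$. By Lemma~\ref{lem:K}, on $B(x,\tau)$ we have
$$|A_m-A(x)|_{L,\tau_m}=O\big(\max(\tau,\tau_m)^{\beta-}\big).$$
Hence $\big((A_m-A(x))\nabla u_m\big)^\mu(x)$ is $O(\tau^{\beta-}\tau_m^{s-})$ if $\tau_m\leq\tau$. If $\tau_m>\tau$, it is $O\big((\tau/\tau_m)^L\tau_m^{(s+\beta)-}\big)$. We sum over $m$ and use \eqref{eq:b1} and \eqref{eq:b2}, to obtain
\begin{equation}\label{eq:twist}
Xv^\mu=A\,b^\mu+O(\tau^{(s+\beta)-}),\qquad Xb^\mu=O(\tau^{(\bar s-1)-}),\qquad v^\mu=O(\tau^r).
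\end{equation}

Let $\kappa=(\bar s-1-r)/2$, which lies in $(0,1)$, and let $T=\tau^{-\kappa}$. For small $\tau$ we have $T\leq T(\tau)$. Suppose that $d(x)\geq3\tau$. By Lemma~\ref{lem:chord}, one of the two horizontal segments of length $T$ issuing from $x$ stays in $\{d\geq2\tau\}$. Average the first relation in \eqref{eq:twist} along it. The average of $A$ is close to $I$, so
$$|b^\mu(x)|=O\big(\tau^r/T+T\tau^{(\bar s-1)-}+\tau^{(s+\beta)-}\big)=O(\tau^{s'-}),$$
where
$$s'=s+\min\Big(\beta,\ \frac{r-1}2,\ \frac{r+1-s}2\Big).$$
By the Hahn--Banach theorem, $b$ is within $O(\tau^{s'-})$ of a polynomial of degree at most $L$ on $B(x,\tau)$. Lemma~\ref{lem:camp} gives $u\in C^{(s'+1)-}$.

\smallskip
\emph{Step 4: conclusion.} Starting from $s=r$, the iteration $s\mapsto s'$ converges to $r+1$. So $u\in C^{(r+2)-}$, and Step 2 applies with $s=r+1$ and $\bar s=r+3$. It gives $(e_n)\in\mathcal Y$ and $Xu\in C^{r+3+3\eps}$. By the remark after Theorem~\ref{thm:lin},
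$$u\in\cD^{r+2-\eps,\,r+3+3\eps}=\cD^{r+2+2\eps,\,r+3+3\eps}.$$
Then $A_n\nabla u_n$ has order $r+1+2\eps$, and \eqref{eq:b1} gives $Xv\in C^{r+1+\eps}$. Therefore $z=(\theta,E,u,v,(e_n))$ lies in $\cZ$ and has norm $O(\delta)$. For this $z$ we have $\hat e_n=e_n$, and $\cF(f,z)=0$ by Lemma~\ref{lem:id}.
\end{proof}

\section{Conclusion and open questions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) After increasing $r$ slightly, we may assume that $r\notin\Z$. By Proposition~\ref{prop:F}(ii) and Lemma~\ref{lem:index}, the restriction of $\cF$ to $W\times\cZ$ has a $C^1$ local inverse $y\mapsto(c(y),z(y))$. By Proposition~\ref{prop:F}(i), for small $f$ the map $y\mapsto-\mathcal G(z(y))f$ is a continuous compact map of a closed ball of radius $C\|f\|_\ell$ in $\cZ'$ into itself. Schauder's theorem provides a fixed point $y$, and then
$$\cF(f+c(y),z(y))=y+\mathcal G(z(y))f=0 .$$
We conclude by Proposition~\ref{prop:F}(iii).

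\smallskip
(b) Assume first that $r\notin\Z$ and $\ell>r+4$. By the implicit function theorem, for small $f$ the equation $\cF(f+c,z)=0$ has a unique small solution $(c,z)=(\mathbf c(f),\mathbf z(f))\in W\times\cZ$, which is $C^1$ in $f$. Uniqueness gives $\mathbf c(f+c')=\mathbf c(f)-c'$ for small $c'\in W$. So $\mathbf c$ is a submersion, and it remains one on any closed subspace containing $W$. Its zero set $\mathcal H$ is a $C^1$ submanifold of codimension $h(r)$.

Each small $f\in\mathcal H$ has a small continuation, by Proposition~\ref{prop:F}(iii). Conversely, suppose that $f$ has a continuation of size at most $\delta_0$. Proposition~\ref{prop:converse} shows that $\mathbf c(f)=0$ and that the continuation is the one determined by $\mathbf z(f)$.

In general, choose a non-integer $r'\in(r_*,r)$ with $\ell>r'+4$, and let $\mathcal H$ be the submanifold just obtained for $r'$. Its codimension is $h(r')=h(r)$, and it contains every small $f$ with a small $C^r$ continuation. Since $\ell>r+3$, part (a) applies to $r$, with some space $W$. Applying it to $tf$ and letting $t\to0$, we see that $W+T_0\mathcal H=C^\ell$. By dimension, $W$ is a complement of $T_0\mathcal H$. If now $f\in\mathcal H$ is small and $c$ is given by (a), then $f$ and $f+c$ both lie in $\mathcal H$, which forces $c=0$. So $f$ has a small $C^r$ continuation.

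\smallskip
(c) After decreasing $r$ slightly, we may assume that $r\notin\Z$. Suppose that $W$ has the property in (a). Apply it to $tf$, with $f$ smooth, divide by $t$, and let $t\to0$ along a subsequence. We obtain $c\in W$ and a solution $(v,b)\in (C^r_\Sigma)^2\times (C^r)^2$ of
\begin{equation}\label{eq:linsys}
Xv=b+\partial_p(f+c)(\cdot,\xi),\qquad Xb=-\partial_x(f+c)(\cdot,\xi),
\end{equation}
with $\|c\|_\ell+\|v\|_r\leq C\|f\|_\ell$. Solutions of \eqref{eq:linsys} are unique. Indeed, in the homogeneous system $b$ is constant and has zero mean, and then $v=0$.

The surface $M_{t_j}$ contains an embedded square of fixed size that misses $\Sigma$. On it let $\Psi=\alpha(x_1/T_j,T_jx_2)$, where $\alpha$ is a fixed non-zero bump function, and take $f=-X^2\Psi$. Then $(\nabla\Psi,\nabla X\Psi)$ solves \eqref{eq:linsys} with $c=0$. So $v-\nabla\Psi$ is the first component of the solution for the datum $c$ alone. The elements of $W$ that admit a $C^r$ solution form a finite dimensional space, on which the solution operator is bounded. Hence $\|\nabla\Psi\|_r\leq C\|f\|_\ell$. But $\|\nabla\Psi\|_r$ is at least a constant times $T_j^{r+1}$, while $\|f\|_\ell=O(T_j^{\ell-2})$. This contradicts $\ell<r+3$.
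\end{proof}

In Theorem~\ref{thm:none}, an invariant surface means a topological surface without boundary, embedded as a closed subset of $T^*M^\circ$, which is a union of orbits. If it is homologous to the zero section, its projection to $M^\circ$ has degree one.

\begin{proof}[Proof of Theorem~\ref{thm:none}]
Add to $\omega$ a small closed complex form supported off $\overline\cN$, to obtain a form $\omega'$ whose absolute periods lie in $\mathbb Q+i\mathbb Q$. It defines a translation structure with the same cone points. Since $2g>2$, the kernel of the period map contains a primitive integer class. We represent it by a non-separating simple closed curve $\gamma\subset M\setminus\overline\cN$.

On an annulus around $\gamma$ we have $\omega'=dF$, where $F$ is an immersion into $\mathbb C$. Let $\chi$ be a smooth function on the annulus, equal to $0$ near one boundary component and to $1$ near the other. On the annulus, replace the metric $|\omega'|^2$ by
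$$|dF_N|^2,\qquad F_N=\big(1+(e^{2\pi i/N}-1)\chi\big)F .$$
For large $N$ this defines a smooth flat metric on $M^\circ$, which tends to $|\omega'|^2$ in $C^\infty$ as $N\to\infty$. Its holonomy along a loop is the rotation by $2\pi/N$ times the intersection number with $\gamma$. So its holonomy group is $\Z/N\Z$.

On a positive energy level, the direction modulo $2\pi/N$ is a continuous first integral $\vartheta$. As in the unfolding of a rational billiard, each level set of $\vartheta$ is a connected $N$-sheeted cover of $M^\circ$ carrying a translation flow. This flow is minimal for all but countably many values of $\vartheta$ \cite{Ke75}.

Let $S$ be a connected invariant surface in the energy level. If $S$ meets a minimal level set, it contains that level set. Otherwise $\vartheta(S)$ is countable and connected, so $S$ is contained in one level set. In either case $S$ equals a level set, by invariance of domain. Hence the degree of every invariant surface is a multiple of $N$.
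\end{proof}

In the opposite direction, some non-flat perturbations keep an open set foliated by invariant graphs, as asked in the second question of \cite{F25}. Every translation surface contains a cylinder \cite{Ma86}, whose closed geodesics we may take to be vertical. On it use the metric $dx_1^2+\varphi(x_1)^2dx_2^2$, where $\varphi$ is close to $1$, equals $1$ near the boundary, and has a non-degenerate minimum. Extend $\varphi$ by $1$ to all of $M$. Then $p_2$ is still a global first integral, and the graphs
$$p=\Big(\sqrt{2E-c^2/\varphi^2},\ c\Big),\qquad c^2<2E\min\varphi^2,$$
are invariant. The minimum of $\varphi$ is a hyperbolic closed geodesic, so this flow is not smoothly conjugate to a flat one.

Two points are left open by Theorem~\ref{thm:main}.

\begin{question}
For $r+3<\ell\leq r_*+4$, do the Hamiltonians with a small $C^r$ continuation still form a $C^1$ submanifold of $C^\ell$? Our proof uses the additional regularity only to differentiate the terms $f_n\circ K_{n+1}$ with respect to the embedding.
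\end{question}

\begin{question}
If no exponent vanishes, does part \textup{(b)} extend to $r=1$, with codimension $11(g-1)+2(\sigma-1)$?
\end{question}

\begin{thebibliography}{MMY12}

\bibitem[AS]{AS} T. Alazard and C. Shao, \emph{KAM via standard fixed point theorems}, arXiv:2312.13971.

\bibitem[CE15]{CE15} J. Chaika and A. Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015), 1--23.

\bibitem[F97]{F97} G. Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146 (1997), 295--344.

\bibitem[F02]{F02} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002), 1--103.

\bibitem[F21]{F21} G. Forni, \emph{Sobolev regularity of solutions of the cohomological equation}, Ergodic Theory Dynam. Systems 41 (2021), 685--789.

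\bibitem[F25]{F25} G. Forni, \emph{Finite codimension stability of invariant surfaces}, arXiv:2502.00898.

\bibitem[FMM]{FMM} G. Forni, S. Marmi and C. Matheus, \emph{Cohomological equation and local conjugacy class of Diophantine interval exchange maps}, arXiv:1712.02509.

\bibitem[FK]{FK} K. Fr\k{a}czek and M. Kim, \emph{Solving the cohomological equation for locally Hamiltonian flows, part II -- global obstructions}, arXiv:2306.02340.

\bibitem[H\"o90]{Ho90} L. H\"ormander, \emph{The Nash--Moser theorem and paradifferential operators}, in: Analysis, et cetera, Academic Press, 1990, 429--449.

\bibitem[Ke75]{Ke75} M. Keane, \emph{Interval exchange transformations}, Math. Z. 141 (1975), 25--31.

\bibitem[MMY05]{MMY05} S. Marmi, P. Moussa and J.-C. Yoccoz, \emph{The cohomological equation for Roth-type interval exchange maps}, J. Amer. Math. Soc. 18 (2005), 823--872.

\bibitem[MMY12]{MMY12} S. Marmi, P. Moussa and J.-C. Yoccoz, \emph{Linearization of generalized interval exchange maps}, Ann. of Math. 176 (2012), 1583--1646.

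\bibitem[MY16]{MY16} S. Marmi and J.-C. Yoccoz, \emph{H\"older regularity of the solutions of the cohomological equation for Roth type interval exchange maps}, Comm. Math. Phys. 344 (2016), 117--139.

\bibitem[Ma86]{Ma86} H. Masur, \emph{Closed trajectories for quadratic differentials with an application to billiards}, Duke Math. J. 53 (1986), 307--314.

\bibitem[Sa04]{Sa04} D. A. Salamon, \emph{The Kolmogorov--Arnold--Moser theorem}, Math. Phys. Electron. J. 10 (2004), Paper 3.

\end{thebibliography}

\end{document}
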